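# The Ramsey-type König's lemma for c.e. trees is equivalent to Ramsey's theorem for pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Flood showed that his principle $\mathsf{RKL}^{(1)}$ lies between $\mathsf{RT}^2_2$ and $\mathsf{SRT}^2_2$, and asked whether it implies $\mathsf{RT}^2_2$. We prove that it does, over $\mathsf{RCA}_0$. Hence the increasing polarized Ramsey theorem $\mathsf{IPT}^2_2$ is also equivalent to $\mathsf{RT}^2_2$. The same construction gives a $\Delta^0_3$ set $A$ such that every infinite subset of $A$ or of its complement has jump of PA degree over $\emptyset'$. It also shows that $\mathsf{COH}$ is omnisciently computably reducible to $\mathsf{RT}^1_2$.

## 1. Introduction

For a set $\Sigma$ of binary strings, let $T_\Sigma$ be its closure under initial segments. A set $H$ is *homogeneous for a path* through a tree $T$ if, for some $c<2$, there are arbitrarily long $\tau\in T$ with $\tau(x)=c$ for all $x\in H$ below $|\tau|$. We consider the following principles.

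- $\mathsf{RKL}^{(1)}$ (Flood [7]): for every infinite $\Sigma$, some infinite set is homogeneous for a path through $T_\Sigma$. The scheme $\mathsf{RKL}^{(<\omega)}$ asserts the same for all infinite arithmetically definable binary trees.
- $\mathsf{IPT}^2_2$ (Dzhafarov and Hirst [5]): for every $f:[\mathbb N]^2\to2$ there are infinite $H_0,H_1$ such that $f(x,y)$ is constant on the pairs $x<y$ with $x\in H_0$ and $y\in H_1$.
- $\mathsf D^n_2$: every $\Delta^0_n$-definable set, or its complement, has an infinite subset.
- $\mathsf{COH}$: every sequence of sets $R=(R_j)_{j\in\mathbb N}$ has a *cohesive* set, that is, an infinite $C$ such that for each $j$, either $C\subseteq^*R_j$ or $C\subseteq^*\overline{R_j}$.

We write $X\gg Y$ if $X$ has PA degree over $Y$.

### Previous results

Flood [7] proved that, over $\mathsf{RCA}_0$,
$$\mathsf{RT}^2_2\ \Rightarrow\ \mathsf{RKL}^{(1)}\ \Rightarrow\ \mathsf{SRT}^2_2,$$
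the second implication being due to Yokoyama. He asked whether $\mathsf{RKL}^{(1)}$, or even $\mathsf{RKL}^{(<\omega)}$, implies $\mathsf{RT}^2_2$. He also asked whether some $\mathsf D^n_2$ implies $\mathsf{COH}$, and whether some arithmetic 2-colouring of $\mathbb N$ has $H'\gg\emptyset'$ for all its infinite homogeneous sets $H$.

Patey [14, §2] notes that $\mathsf{IPT}^2_2$ is equivalent to the relativized Ramsey-type König's lemma. He proved [15] that it yields diagonally noncomputable functions relative to $\emptyset'$. Together with the nonstandard model of Chong, Slaman and Yang [4], this shows that it does not follow from $\mathsf{SRT}^2_2$.

The December 2024 update of [14] leaves open whether $\mathsf{IPT}^2_2$ implies $\mathsf{RT}^2_2$. It also leaves open whether *any* 2-colouring of $\mathbb N$, of any complexity, has $H'\gg\emptyset'$ for all its infinite homogeneous sets. The relativized form of this question asks whether $\mathsf{COH}$ is omnisciently computably reducible to $\mathsf{RT}^1_2$ [1, 6]. The main partial results were negative:

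- Every set has an infinite non-high subset in it or in its complement (Monin and Patey [12]).
- No $\Delta^0_2$ colouring has the required property, and $\mathsf{SRT}^2_2$ does not imply $\mathsf{COH}$ in $\omega$-models (Monin and Patey [13]).
- There is no omniscient reduction that uses a colouring hyperarithmetic in $R$ and only finitely many Turing functionals (Dzhafarov and Patey [6]).

### New results

**Theorem A.** Over $\mathsf{RCA}_0$, the principles $\mathsf{RKL}^{(1)}$, $\mathsf{IPT}^2_2$ and $\mathsf{RT}^2_2$ are equivalent. In particular, $\mathsf{RKL}^{(<\omega)}$ implies $\mathsf{RT}^2_2$.

A single application suffices to obtain a cohesive set.

**Theorem B.** Let $R$ be a sequence of subsets of $\omega$.

1. There is an infinite set of strings $\Sigma$, uniformly computable in $R$, such that $R\oplus H$ computes an $R$-cohesive set whenever $H$ is infinite and homogeneous for a path through $T_\Sigma$.
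2. Every $P\gg R'$ computes a set $A$ such that $R\oplus H$ computes an $R$-cohesive set whenever $H$ is an infinite subset of $A$ or of $\overline A$.

Thus $\mathsf{COH}$ is computably reducible to $\mathsf{RKL}^{(1)}$, and omnisciently computably reducible to $\mathsf{RT}^1_2$.

**Theorem C.**

1. For $P\ge_T\emptyset'$, the following are equivalent:
   - $P\gg\emptyset'$;
   - $P$ computes a set $A$ such that $H'\gg\emptyset'$ for every infinite subset $H$ of $A$ or of $\overline A$.

   In particular, there is such a set $A$ that is $\Delta^0_3$.
2. $\mathsf{RCA}_0+\mathsf I\Sigma^0_2$ proves $\mathsf D^3_2\to\mathsf{RT}^2_2$.

This answers the questions above positively, except that the implication from $\mathsf D^3_2$ uses $\mathsf I\Sigma^0_2$. By [13], the index 3 is optimal in both parts of Theorem C.

### The main proposition

Call an infinite set $H$ *weakly homogeneous* for $f:[\mathbb N]^2\to2$ if there is $c<2$ such that
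$$\forall s\ \exists y\ge s\ \forall u\in H\cap[0,s)\quad f(u,y)=c. \tag{1}$$
All three theorems come from the following proposition and its proof.

**Proposition 1** ($\mathsf{RCA}_0+\mathsf B\Sigma^0_2$). If $R$ has no cohesive set, then some $f:[\mathbb N]^2\to2$ has no weakly homogeneous set.

We attach to each number a finite history, and colour a pair by the parity of a sum of products of comparisons between the two histories. From a weakly homogeneous set we then extract twelve pairs that all have colour $c$, but whose colours have odd sum.

The histories are the latest appearance records of automata theory [8]. The colouring is in the spirit of Todorčević's oscillation colourings [17].

## 2. Background

We use the following standard facts; see [9, 10, 16]. Formulas may contain set parameters, and "infinite" means unbounded.

- $\mathsf{RCA}_0$ proves $\mathsf B\Sigma^0_1$ and bounded $\Sigma^0_1$ comprehension. It also proves that every infinite $\Sigma^0_1$-definable set has an injective enumeration.
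- $\mathsf B\Sigma^0_2$ is equivalent to the infinite pigeonhole principle for arbitrarily many colours. It implies that $\Sigma^0_2$ formulas are closed under bounded quantification.
- $\mathsf B\Sigma^0_2$ proves the *limit lemma*: every predicate that is both $\Sigma^0_2$ and $\Pi^0_2$ has a $\{0,1\}$-valued approximation that converges uniformly on bounded sets.
- $\mathsf I\Sigma^0_2$ implies $\mathsf B\Sigma^0_2$ and bounded $\Sigma^0_2$ comprehension.

The following published results are used only in Section 6.

**(K1)** Over $\mathsf{RCA}_0$, each of $\mathsf{RKL}^{(1)}$ and $\mathsf D^2_2$ implies $\mathsf{SRT}^2_2$ [7, 3]. Moreover $\mathsf{SRT}^2_2$ implies $\mathsf B\Sigma^0_2$, and $\mathsf{SRT}^2_2+\mathsf{COH}$ implies $\mathsf{RT}^2_2$ [2].

**(K2)** If $X$ computes a cohesive set for the sequence of all primitive recursive sets, then $X'\gg\emptyset'$ [11].

**(K3)** If $Z'\not\gg\emptyset'$ and $A\le_TZ'$, then $A$ or $\overline A$ has an infinite subset $H$ with $(H\oplus Z)'\not\gg\emptyset'$ [13, Theorem 1.3].

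**In Sections 3–5 we work in $\mathsf{RCA}_0+\mathsf B\Sigma^0_2$ and assume that $R$ has no cohesive set.**

## 3. Labelling the stages

A *labelling* is a surjection $e:\mathbb N\to\mathbb N$ with $e(0)=0$. We call $e(z)$ the *label* of the *stage* $z$. A label $n$ is *recurrent* if $e^{-1}(n)$ is infinite, and *transient* otherwise.

**Lemma 2.** There is a labelling with the following properties.

- **(E1)** The transient labels are not $\Pi^0_2$-definable, with any parameters.
- **(E2)** For each recurrent $n$ there is $k$ such that every label $\le n$ occurring at a stage $>k$ is recurrent.

If $\mathsf I\Sigma^0_2$ holds, the labelling can be computed from $R$ by a fixed procedure.

*Proof.* We first show that every $\Sigma^0_2$-definable $S$ with $0\notin S$ is the collection of transient labels of some labelling. Write
$$n\notin S\iff\forall w\,\exists v\ \theta(n,w,v),$$
with $\theta$ bounded. Enumerate without repetition the pairs $(n,l)$ such that $\forall w<l\ \exists v\ \theta(n,w,v)$, starting with $(0,0)$. Let $e(z)$ be the first coordinate of the $z$-th pair. Every $(n,0)$ is listed, so $e$ is onto. A label $n$ is recurrent exactly when $n\notin S$. It remains to choose $S$.

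*Case 1: $\mathsf I\Sigma^0_2$ holds.* For a binary string $\sigma$, put
$$R_\sigma=\{z:\forall j<|\sigma|\ \ R_j(z)=\sigma(j)\}.$$
Identify strings with numbers so that the empty string is $0$, and let $S=\{\sigma:R_\sigma\text{ is finite}\}$. Bounded $\Sigma^0_2$ comprehension and $\mathsf B\Sigma^0_2$ give (E2).

Suppose $S$ is $\Pi^0_2$. We build a cohesive set by the argument of Jockusch and Stephan [11]. Let $\lambda_n$ be the lexicographically least $\sigma\in2^n$ with $R_\sigma$ infinite. It exists by the pigeonhole principle and bounded comprehension, and $\lambda_{n+1}$ extends $\lambda_n$. The limit lemma for $S$ gives approximations $\lambda_{n,s}$ that converge to $\lambda_n$, uniformly on bounded sets of $n$.

Define $z_0<z_1<\cdots$ as follows. To find $z_i$, search for $s\ge i$ and a number, larger than the previous terms, that lies in $R_{\lambda_{n,s}}$ for all $n\le i$. The search succeeds because $R_{\lambda_i}$ is infinite. For each $n$, almost all $z_i$ lie in $R_{\lambda_n}$. So $\{z_i:i\in\mathbb N\}$ is cohesive, a contradiction. This proves (E1).

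*Case 2: $\mathsf I\Sigma^0_2$ fails.* Take a $\Sigma^0_2$ formula $\varphi$ and a number $d$ such that $\varphi(0)$, $\forall i\,(\varphi(i)\to\varphi(i+1))$ and $\neg\varphi(d)$. Then
$$I=\{i:\forall j\le i\ \varphi(j)\}$$
is a $\Sigma^0_2$-definable initial segment that contains $0$, is closed under successor, and omits $d$. Let
$$S=\{n:\max(d-n,0)\in I\}.$$
Then $0\notin S$ and $S$ is closed upwards, so (E2) is trivial.

If $S$ were $\Pi^0_2$, then $I$ would be both $\Sigma^0_2$ and $\Pi^0_2$. By the limit lemma it would be a finite set, and so have a largest element. This is impossible, so (E1) holds. ∎

Fix a labelling $e$ as in Lemma 2.

## 4. The colouring

A *history* is a finite set of stages with pairwise distinct labels, viewed as an increasing list. The history of $x$ is
$$L(x)=\{z\le x:\ e(z')\ne e(z)\text{ whenever }z<z'\le x\}.$$
It consists of the last occurrence of each label seen by stage $x$.

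**Patterns.** Let $\rho_N(z)$ be the binary string $(R_j(z))_{j<\min(N,z)}$. The *$N$-pattern* $\alpha|N$ of a history $\alpha$ is the list of the pairs
$$\bigl(e(z),\rho_N(z)\bigr)\qquad(z\in\alpha,\ e(z)<N),$$
in increasing order of $z$.

For each $N$ there are finitely many $N$-patterns. The pattern $\alpha|N$ determines $\alpha|M$ for all $M\le N$. Distinct histories have distinct $N$-patterns for large $N$, because the length of $\rho_N(z)$ is then $z$.

**Comparison.** Put $t(\alpha,\alpha)=0$. For $\alpha\ne\beta$, take the least $N$ with $\alpha|N\ne\beta|N$. Put $t(\alpha,\beta)=1$ if the numerical code of $\alpha|N$ is smaller than that of $\beta|N$, and $t(\alpha,\beta)=0$ otherwise. We use only the following property.

**(T)** If $\alpha|N\ne\beta|N$, then $t(\alpha,\beta)$ depends only on these two patterns, and $t(\alpha,\beta)+t(\beta,\alpha)=1$.

Accordingly, we also write $t(\pi,\pi')$ when $\pi,\pi'$ are distinct $N$-patterns.

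**Definition of $f$.** Let $\operatorname{cut}_n(\alpha,\beta)$ be the shortest nonempty initial segment of $\alpha$ whose last element $z$ satisfies $z\notin\beta$ and $e(z)\le n$. If there is none, let it be empty. For $x<y$, put
$$\varepsilon_n(x,y)=t\Bigl(\operatorname{cut}_n\bigl(L(x),L(y)\bigr),\ \operatorname{cut}_n\bigl(L(y),L(x)\bigr)\Bigr),$$
and define
$$f(x,y)=\sum_{n<x}\varepsilon_n(x,y)\,\varepsilon_{n+1}(x,y)\pmod 2. \tag{2}$$
This colouring is uniformly computable from $R\oplus e$.

## 5. Proof of Proposition 1

### 5.1. Stems

Let $q$ be recurrent. By (E2) and bounded $\Sigma^0_1$ comprehension, the recurrent labels $\le q$ form a finite set. For $n\le q$ we can therefore define the function
$$L_n(x)=\text{the shortest initial segment of }L(x)\text{ containing a stage with recurrent label}\le n.$$
It is total because $e(0)=0$ and $0$ is recurrent. It does not depend on the choice of $q$. For $n\le m\le q$ we have the following.

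**(L1)** $L_m(x)$ is an initial segment of $L_n(x)$ and is determined by it.

**(L2)** If $n<N$, then $L(x)|N$ determines $L_n(x)|N$. If $m<N$, then $L_n(x)|N$ determines $L_m(x)|N$.

**(L3)** $\max L_n(x)\to\infty$ as $x\to\infty$.

For (L1) and (L2), cut the given list after its first entry with a recurrent label $\le n$, respectively $\le m$. For (L3), given $u$, use $\mathsf B\Sigma^0_1$ to find $x_0$ such that every recurrent label $\le n$ occurs in $(u,x_0]$. Then $\max L_n(x)>u$ for all $x\ge x_0$.

In the next two lemmas, $w^1,\dots,w^r$ are functions with $w^l_s\ge s$ for all $l$ and $s$. We need only $r\le6$.

**Lemma 3 (agreement).** There are a recurrent label $n$ and an infinite set $E$ such that
$$L_n(w^1_s)=\dots=L_n(w^r_s)\qquad\text{for all }s\in E.$$

*Proof.* Let $\psi(n)$ be the following $\Pi^0_2$ statement: for infinitely many $s$, the histories $L(w^1_s),\dots,L(w^r_s)$ have a common initial segment that contains a stage labelled $n$.

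Suppose $n$ is transient, and let $z$ be its last occurrence. For $x\ge z$, the sets $L(x)\cap[0,z]$ contain $z$ and are nonincreasing in $x$. So they are eventually constant, and $\psi(n)$ holds.

Thus $\psi$ holds of all transient labels. By (E1), it also holds of some recurrent $n$. Let $E$ be the set of those $s$ that witness $\psi(n)$. For $s\in E$, each $L_n(w^l_s)$ lies within the common initial segment, so they are all equal. ∎

**Lemma 4 (splitting).** Let $n$ be recurrent and $E$ infinite. There are $N>n$ and infinite sets $E_0,E_1,E_2\subseteq E$ such that:

1. on each $E_a$, each of the patterns $L(w^l_s)|N$ is constant;
2. the three resulting values of $L_n(w^1_s)|N$ are pairwise distinct.

*Proof.* Put $z_s=\max L_n(w^1_s)$, so that $z_s\to\infty$ by (L3).

For every infinite $F\subseteq E$ there is $j$ such that both $\{s\in F:z_s\in R_j\}$ and $\{s\in F:z_s\notin R_j\}$ are infinite. Otherwise the range of a strictly increasing subsequence of $(z_s)_{s\in F}$ would be cohesive.

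Apply this twice. We obtain $j,j'$ and infinite sets $F_0,F_1,F_2\subseteq E$ such that $R_j$ or $R_{j'}$ separates $z_s$ from $z_{s'}$ whenever $s$ and $s'$ lie in different sets $F_a$.

Take $N>\max(n,j,j')$, and discard the boundedly many $s$ with $z_s<N$. By the pigeonhole principle, shrink each $F_a$ to an infinite $E_a$ satisfying condition 1. The last entry of $L_n(w^1_s)|N$ records $R_j(z_s)$ and $R_{j'}(z_s)$, which gives condition 2. ∎

### 5.2. Choosing twelve pairs

Suppose $H$ is weakly homogeneous for $f$, with colour $c$. By (1), we can find by search sequences $x_s,y_s\ge s$ such that
$$x_s\in H,\qquad f(u,y_s)=c\quad\text{for all }u\in H\cap[0,s). \tag{3}$$
Below, $a,a'$ range over $\{0,1,2\}$ and $b,b'$ over $\{0,1\}$.

**First round.** Apply Lemma 3 to these two sequences, obtaining a recurrent label $p$ and an infinite set. Apply Lemma 4 to this label and set, obtaining $M>p$ and $E_0,E_1,E_2$. Let $(x_{a,i},y_{a,i})$ be $(x_s,y_s)$, where $s$ is the $i$-th element of $E_a$. Note that $s\ge i$. Then:

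**(P1)** $L_p(x_{a,i})=L_p(y_{a,i})$ for all $a$ and $i$.

**(P2)** The patterns $L(x_{a,i})|M$ and $L(y_{a,i})|M$ do not depend on $i$. The three patterns
$$\tau_a=L_p(x_{a,i})|M=L_p(y_{a,i})|M$$
are pairwise distinct.

**Second round.** Apply Lemma 3 to the three sequences $(y_{a,i})_i$. We obtain a recurrent label $q$ and an infinite set $D$ such that:

**(Q1)** $L_q(y_{0,i})=L_q(y_{1,i})=L_q(y_{2,i})$ for all $i\in D$.

We have $q>p$, since otherwise (Q1) and (L1) would give $\tau_0=\tau_1$.

Apply Lemma 4 to $q$, $D$ and all six sequences $(x_{a,i})_i$, $(y_{a,i})_i$, with $(y_{0,i})_i$ listed first. Keep two of the three resulting sets. This gives $N>q$ and infinite $D_0,D_1\subseteq D$ such that:

**(Q2)** On each $D_b$, the six patterns $L(x_{a,i})|N$ and $L(y_{a,i})|N$ are constant. The value of $L_q(y_{0,i})|N$ on $D_0$ differs from its value on $D_1$.

**The points.** Take $k$ from (E2) for $q$. Choose $i_b\in D_b$ with $i_b\ge\max(k,q)$, and put
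$$u_{ba}=x_{a,i_b}\in H.$$
Let $U$ be the largest of these six numbers. By (L3), choose $j_b\in D_b$ with $j_b>U$ and $\max L_q(y_{0,j_b})>U$. Put
$$v_{ba}=y_{a,j_b},\qquad \alpha_b=L_q(v_{ba}).$$
By (Q1), $\alpha_b$ does not depend on $a$. Also $\max\alpha_b>U$.

Consider the twelve pairs
$$(u_{b'a'},\,v_{ba})\qquad\text{with }b'\ne b\text{ and }a'\ne a.$$
By (3), each has colour $c$. Hence
$$\sum_{b'\ne b,\ a'\ne a}f(u_{b'a'},v_{ba})\equiv0\pmod2. \tag{4}$$

### 5.3. The sum is odd

Let $(u,v)$ be one of the twelve pairs. We claim that
$$\varepsilon_n(u,v)=t\bigl(L_n(u),L_n(v)\bigr)\qquad\text{for all }n\le q. \tag{5}$$
A transient label $\le q$ does not occur after $k$, and $k\le u<v$. So its last occurrence lies in both $L(u)$ and $L(v)$.

Every stage of $L(v)$ with a recurrent label $\le q$ is at least $\max L_q(v)$, which exceeds $u$. So no stage with such a label lies in both histories.

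Therefore, among the stages of either history with label $\le q$, those missing from the other history are exactly those with a recurrent label. The two cuts defining $\varepsilon_n(u,v)$ are thus $L_n(u)$ and $L_n(v)$, which proves (5).

Since $u\ge q$, we may split the sum (2) into the ranges $n<p$, $\ p\le n<q$ and $q\le n<u$. We total each range over the twelve pairs, working modulo 2.

**The range $n<p$ contributes 0.** These terms involve only the $\varepsilon_n$ with $n\le p$. Fix such an $n$.

By (P2) and (L2), the pattern $L_n(u_{b'a'})|M$ depends only on $a'$, and $L_n(v_{ba})|M$ depends only on $a$. These two patterns differ, because they determine $\tau_{a'}$ and $\tau_a$ respectively.

By (5) and (T), $\varepsilon_n(u_{b'a'},v_{ba})$ depends only on $(a',a)$. So the contributions of $(b',b)=(0,1)$ and $(b',b)=(1,0)$ cancel. We also record that
$$\varepsilon_p(u_{b'a'},v_{ba})=t(\tau_{a'},\tau_a). \tag{6}$$

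**The range $q\le n<u$ contributes 0.** Fix $u=u_{b'a'}$, let $b=1-b'$, and let $n\ge q$.

The last element of $\alpha_b$ lies outside $L(u)$ and has label $\le n$. So $\operatorname{cut}_n(L(v_{ba}),L(u))$ is determined by $\alpha_b$ and $u$.

The other cut, $\operatorname{cut}_n(L(u),L(v_{ba}))$, is determined by $u$ and the set
$$L(v_{ba})\cap[0,u]=\alpha_b\cap[0,u].$$
Thus $\varepsilon_n(u,v_{ba})$ does not depend on $a$. The contributions of the two values $a\ne a'$ cancel.

**The range $p\le n<q$ contributes 1.** Let $p\le n\le q$. By (P1) and (L1), $L_n(x_{a,i_b})=L_n(y_{a,i_b})$. By (Q2) and (L2), $L_n(y_{a,i_b})|N=L_n(y_{a,j_b})|N$. So we may define
$$\pi^n_{ba}=L_n(u_{ba})|N=L_n(v_{ba})|N.$$
We have $\pi^q_{ba}=\alpha_b|N$, and $\alpha_0|N\ne\alpha_1|N$ by (Q2). By (L2), it follows that $\pi^n_{0a}\ne\pi^n_{1a'}$ for all $a,a'$.

Group the twelve pairs into six couples, one for each ordered pair $(a',a)$ with $a'\ne a$:
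$$(u_{1a'},v_{0a})\quad\text{and}\quad(u_{0a},v_{1a'}).$$
Fix a couple and put $\delta_n=t(\pi^n_{1a'},\pi^n_{0a})$. By (5) and (T), for $p\le n\le q$,
$$\varepsilon_n(u_{1a'},v_{0a})=\delta_n,\qquad \varepsilon_n(u_{0a},v_{1a'})=1-\delta_n.$$
The contribution of this couple telescopes:
$$\sum_{p\le n<q}\bigl[\delta_n\delta_{n+1}+(1-\delta_n)(1-\delta_{n+1})\bigr]\equiv\sum_{p\le n<q}(1+\delta_n+\delta_{n+1})\equiv(q-p)+\delta_p+\delta_q.$$

The numbers $q-p$ and $\delta_q=t(\alpha_1,\alpha_0)$ are the same for all six couples, so they cancel. By (6), what remains is
$$\sum_{a'\ne a}t(\tau_{a'},\tau_a).$$
By (T), each of the three unordered pairs $\{a,a'\}$ contributes exactly 1 to this sum. So it equals 3, which is odd.

The left side of (4) is therefore odd, a contradiction. Hence the colouring (2) has no weakly homogeneous set, and Proposition 1 is proved. ∎

## 6. Proofs of the theorems

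For $f:[\mathbb N]^2\to2$, let $\sigma_y$ be the string of length $y$ with $\sigma_y(x)=f(x,y)$. Put $\Sigma_f=\{\sigma_y:y\in\mathbb N\}$, as in [7]. A string of length $\ge s$ in $T_{\Sigma_f}$ is an initial segment of some $\sigma_y$ with $y\ge s$. Hence:

**(W)** Every infinite set homogeneous for a path through $T_{\Sigma_f}$ is weakly homogeneous for $f$.

### Proof of Theorem A

Clearly $\mathsf{RT}^2_2$ implies $\mathsf{IPT}^2_2$.

The implication from $\mathsf{IPT}^2_2$ to $\mathsf{RKL}^{(1)}$ is known (see [7, 14]), and we recall the argument. Given an infinite $\Sigma$, let $\eta_y$ be its first string of length at least $y$, and put $f(x,y)=\eta_y(x)$. Take $H_0,H_1$ from $\mathsf{IPT}^2_2$. The strings $\eta_y{\upharpoonright}y$ for $y\in H_1$ show that $H_0$ is homogeneous for a path through $T_\Sigma$.

Now assume $\mathsf{RKL}^{(1)}$. By (K1), $\mathsf{SRT}^2_2$ and $\mathsf B\Sigma^0_2$ hold. By (W), every 2-colouring of pairs has a weakly homogeneous set. Proposition 1 gives $\mathsf{COH}$, and (K1) then gives $\mathsf{RT}^2_2$.

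Finally, $\mathsf{RKL}^{(1)}$ is an instance of the scheme $\mathsf{RKL}^{(<\omega)}$. ∎

### Proof of Theorem B

(1) Compute $e$ from $R$ by the procedure in Case 1 of Lemma 2, define $f$ by (2), and put $\Sigma=\Sigma_f$. These definitions make sense for every $R$.

Let $H$ be infinite and homogeneous for a path through $T_\Sigma$. The sets computable from $R\oplus H$ form an $\omega$-model $\mathcal M$ of $\mathsf{RCA}_0+\mathsf I\Sigma^0_2$.

Suppose $\mathcal M$ contains no $R$-cohesive set. Then Sections 3–5 apply in $\mathcal M$, with this same $e$ and $f$. They show that $\mathcal M$ contains no weakly homogeneous set for $f$. But $H$ is one by (W), a contradiction.

(2) The tree $T_\Sigma$ is infinite and $R'$-computable, so $P$ computes a path $A$ through it. Every infinite subset of $A$ or of $\overline A$ is homogeneous for a path through $T_\Sigma$. Now apply part (1). ∎

### Proof of Theorem C

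(1) If $P\gg\emptyset'$, apply Theorem B(2) to the sequence of all primitive recursive sets and use (K2). Taking $P=\emptyset''$ gives a $\Delta^0_3$ set.

Conversely, suppose $P\ge_T\emptyset'$, $P\not\gg\emptyset'$ and $A\le_TP$. By Friedberg's jump inversion theorem, there is $Z$ with $Z'\equiv_TP$. By (K3), some infinite subset $H$ of $A$ or of $\overline A$ satisfies $(H\oplus Z)'\not\gg\emptyset'$. Hence $H'\not\gg\emptyset'$.

(2) Assume $\mathsf I\Sigma^0_2$ and $\mathsf D^3_2$, and let $f:[\mathbb N]^2\to2$. Let $\mu_n$ be the lexicographically least string of length $n$ that is an initial segment of infinitely many $\sigma_y$. It exists by the pigeonhole principle and bounded $\Sigma^0_2$ comprehension, and $\mu_{n+1}$ extends $\mu_n$.

The relation "$\sigma=\mu_{|\sigma|}$" is the conjunction of a $\Pi^0_2$ formula and a $\Sigma^0_2$ formula. So $\bigcup_n\mu_n$ is the characteristic function of a $\Delta^0_3$-definable set. By $\mathsf D^3_2$, this set or its complement has an infinite subset, and any such subset is weakly homogeneous for $f$.

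Since $f$ was arbitrary, Proposition 1 gives $\mathsf{COH}$. As $\mathsf D^3_2$ implies $\mathsf D^2_2$, (K1) gives $\mathsf{RT}^2_2$. ∎

## 7. Remarks

1. By Theorem A and [13], there is an $\omega$-model of $\mathsf{SRT}^2_2$ in which both $\mathsf{RKL}^{(1)}$ and $\mathsf{IPT}^2_2$ fail. The earlier separation used a nonstandard model.
2. In Theorem B, the cohesive set is computed from $R\oplus H$ non-uniformly. This is unavoidable: by [6], even finitely many functionals do not suffice in general for an $A$ arithmetic in $R$.
3. By [12], the conclusion $H'\gg\emptyset'$ in Theorem C cannot be strengthened to $H'\ge_T\emptyset''$.
4. We do not know whether $\mathsf I\Sigma^0_2$ can be removed from Theorem C(2). Theorem A needs no induction beyond $\mathsf{RCA}_0$.
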